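\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,url,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\En}{\mathscr{E}}
\newcommand{\Dom}{\mathscr{D}}
\newcommand{\Jac}{\mathscr{J}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\HS}{\mathrm{HS}}

\title{A Strong Free Bobkov Inequality in Several Variables, with Matrix Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a free analog of the strong form of Bobkov's Gaussian inequality, for any number of semicircular variables and with matrix coefficients, and we find all cases of equality. It implies free isoperimetry in enlargement form: a Lipschitz function of a semicircular system is distributed as a Lipschitz function of one semicircular variable, with the same constant. In particular, the law of every non-constant self-adjoint polynomial dominates an explicit semicircular arc spanning its whole spectrum. The integrality of traces of projections is a degenerate case. We extend the inequality to free Gibbs laws with convex potentials. The proof rests on an exact sum rule for Hankel operators on the full Fock space.
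\end{abstract}

\section{Introduction.}
Let $\gamma$ be the standard Gaussian measure on $\mathbb{R}^d$, let $F$ be the normal distribution function, and put $I=F'\circ F^{-1}$. Bobkov \cite{Bobkov} proved that every smooth $f:\mathbb{R}^d\to[0,1]$ satisfies
\begin{equation}\label{eq:classical}
I\left(\int f\,d\gamma\right)\leq\int\sqrt{I(f)^2+\Vert\nabla f\Vert^2}\,d\gamma .
\end{equation}
Equality holds on the whole family $f(x)=F(b+\langle a,x\rangle)$. Three limits of \eqref{eq:classical} give the sharp Poincar\'e, logarithmic Sobolev and isoperimetric inequalities. In the enlargement form of Sudakov--Tsirelson and Borell \cite{ST,Borell}, the last of these says that a Lipschitz function of a Gaussian vector has the law of a Lipschitz function of one Gaussian variable, with the same constant. Bakry and Ledoux \cite{BL} extended \eqref{eq:classical} to uniformly log-concave measures.

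Shlyakhtenko \cite{Shl} recently obtained, for one semicircular variable, a free analog of the weak form $I(\int f)-\int I(f)\leq\int\Vert\nabla f\Vert$ of \eqref{eq:classical}. He asked about multi-variable and operator-valued generalizations. The free gradient is non-local, so the classical passages between different forms of isoperimetry are not available, and each form is a separate problem.

In this paper we prove a free counterpart of the strong form \eqref{eq:classical}, in any number of variables and with matrix coefficients. Let $S_1,\dots,S_n$, $1\leq n\leq\infty$, be free semicircular variables of variance one, generating the tracial von Neumann algebra $(M,\tau)$. On $M_m(M)$ we use the \emph{unnormalized} trace $\tau_m=\Tr\otimes\tau$ and the norm $\Vert x\Vert_2^2=\tau_m(x^*x)$. We write
$$\En(f)=\sum_j\Vert\partial_jf\Vert_2^2\in[0,\infty]$$
for the Dirichlet form of the free difference quotients \cite{Voiculescu}, summed over the entries of $f$.

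\begin{theorem}\label{thrm:main}
Let $f\in M_m(M)$ be self-adjoint, with $\En(f)<\infty$. Then
\begin{equation}\label{eq:main}
K(\tau_m(f))\leq\tau_m(K(f))+\tfrac14\En(W(f)).
\end{equation}
Equality holds if and only if either $W(f)=1$ or
\begin{equation}\label{eq:extremal}
W(f)=(1-e)\otimes1+e\otimes\frac{Y-i}{Y+i},\qquad Y=b+\sum_ja_jS_j,
\end{equation}
where $e\in M_m(\mathbb{C})$ is a rank one projection, $b$ is real and $(a_j)$ is real and square summable.
\end{theorem}

Here $K$ and $W$ are the $1$-periodic functions
$$K(x)=\sin^2\theta(x),\qquad W(x)=e^{2i\theta(x)},$$
where $\theta$ is the inverse of the increasing bijection
$$\Theta:\mathbb{R}\to\mathbb{R},\qquad\Theta(t)=\frac{t-\sin t\cos t}{\pi}.$$
Let $\sigma(dx)=\frac1{2\pi}\sqrt{4-x^2}\,dx$ be the semicircle law. Its quantile map is $\alpha(x)=-2\cos\theta(x)$, $0\leq x\leq1$. Thus on $[0,1]$ the profile $K=1-\alpha^2/4$ is, up to a constant, the \emph{square} of the semicircle density composed with the quantile map. The profile of \cite{Shl} is the cube. Even for $n=m=1$, \eqref{eq:main} is a different inequality from the $L^1$ inequality of \cite{Shl}, and we do not derive either one from the other.

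The analogy with \eqref{eq:classical} lies in the extremals and in the limiting cases. For $m=1$ and $0\leq f\leq1$, equality holds exactly for $f=0$, $f=1$ and
$$f=\Psi\Big(b+\sum_ja_jS_j\Big),\qquad
\Psi(y)=\Theta\Big(\frac\pi2+\arctan y\Big)=\frac2\pi\int_{-\infty}^y\frac{ds}{(1+s^2)^2}.$$
Expanding \eqref{eq:main} at a constant $f\in(0,1)$ gives the free Poincar\'e inequality \cite{Biane}. Taking $f=\Theta(\varepsilon g)$ with $g\geq0$ and $\varepsilon\to0$ gives the sharp Sobolev inequality $\Vert g\Vert_3^2\leq\Vert g\Vert_2^2+\En(g)$; for Sobolev inequalities with this exponent under a curvature condition, see \cite{Ricci}. Finally, if elements $0\leq f_k\leq1$ of finite energy converge in $L^2$ to an arbitrary projection $p$, then
$$\liminf_k\tfrac14\En(W(f_k))\geq K(\tau_m(p)).$$
Equality holds for the half-space $p=1_{(a,\infty)}(S_1)$ and $f_k=\Psi(k(S_1-a))$. So the left-hand side plays the role of a perimeter.

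The main consequence of Theorem~\ref{thrm:main} is isoperimetry in enlargement form. For $f$ of finite energy put
$$\Lip(f)^2=\sup\Big\{\sum_j\Vert x\cdot\partial_jf\cdot y\Vert_2^2:\ x,y\in M_m(M),\ \Vert x\Vert_2,\Vert y\Vert_2\leq1\Big\},$$
where $(c\otimes x)\cdot(c'\otimes a\otimes b)\cdot(c''\otimes y)=cc'c''\otimes xa\otimes by$. This quantity is finite for all matrix polynomials. For $m=1$ its square is at most the norm of $\sum_j\partial_jf(\partial_jf)^*$ in $M\bar\otimes M^{op}$.

\begin{theorem}\label{thrm:Lipschitz}
Let $f\in M_m(M)$ be self-adjoint, with $L=\Lip(f)<\infty$, and let $\mu$ be its spectral measure with respect to $\tau_m$. Then there are nondecreasing $L$-Lipschitz functions $\lambda_1,\dots,\lambda_m$ on $[-2,2]$, with $\lambda_k(2)\leq\lambda_{k+1}(-2)$, such that
$$\mu=\sum_{k=1}^m(\lambda_k)_*\sigma .$$
If $L>0$, then on each interval $[s_k,t_k]=[\lambda_k(-2),\lambda_k(2)]$ we have
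\begin{equation}\label{eq:density}
\mu(dx)\geq\frac{\sqrt{(x-s_k)(t_k-x)}}{2\pi L^2}\,dx .
\end{equation}
\end{theorem}

Both statements are sharp, as $f=\operatorname{diag}(c_k+LS_1)$ with well separated $c_k$ shows. For $m=1$, Theorem~\ref{thrm:Lipschitz} implies that among pairs of projections with given traces, opposite half-spaces are the farthest apart (Corollary~\ref{cor:enlargement}).

Theorem~\ref{thrm:Lipschitz} also applies to limit distributions of polynomials in independent GUE matrices. It is known that these have connected support \cite{PV,HST}, no atoms (unless the polynomial is constant) and algebraic Cauchy transform \cite{SS}. The edges of quadratic polynomials were classified in \cite{FKN}. For linear pencils, square root edges and cubic root cusps were established in \cite{AEK} under a flatness assumption. Inequality \eqref{eq:density} needs no assumption on the polynomial. For scalar coefficients, it shows that the density cannot vanish inside the spectrum, so that there are no cusps, and that it decays no faster than a square root at the edges. For matrix coefficients, the density can vanish inside the spectrum only where the distribution function reaches an integer. For a pencil $a_0\otimes1+\sum a_j\otimes S_j$, the constant $L$ is the weak variance parameter $\sigma_*$ of \cite{BBvH}. So the spectrum is a union of $m$ intervals of length at most $4\sigma_*$.

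The periodicity of $K$ is forced by the projections of $M_m(\mathbb{C})$, which have zero energy. For the same reason, no inequality of this shape with a nonzero profile can hold with coefficients in a diffuse algebra. Conversely, if $p$ is a projection of finite energy, then \eqref{eq:main} reads $K(\tau_m(p))\leq0$, so $\tau_m(p)$ is an integer. By holomorphic functional calculus the same holds for all projections in $M_m(C^*(S_1,\dots,S_n))$. Thus \eqref{eq:main} is also a sharp quantitative form of the integrality of traces that goes back to Pimsner and Voiculescu \cite{PV}; see also \cite{HST,AEK}.

In Section~\ref{sec:Gibbs} we extend \eqref{eq:main} and Theorem~\ref{thrm:Lipschitz} to the free Gibbs laws of Guionnet and Shlyakhtenko \cite{GS}, with the optimal dependence on the convexity constant (Theorem~\ref{thrm:Gibbs}). This is the corresponding analog of the Bakry--Ledoux theorem.

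All of these results come from an identity, which we prove first. Realize $M$ on the full Fock space, let $r_j$ be the right creation operators, and put $\Phi(x)=\sum_jr_jxr_j^*$, applied entrywise to matrices.

\begin{theorem}\label{thrm:sumRule}
Let $\vartheta\in M_m(M)$ be self-adjoint, with $\En(\vartheta)<\infty$. Then the unitary $e^{2i\vartheta}e^{-2i\Phi(\vartheta)}$ differs from $1$ by a Hilbert--Schmidt operator. If $e^{2i\delta_k}$, $-\pi/2<\delta_k\leq\pi/2$, are its eigenvalues, listed with multiplicity, then
\begin{align}
\sum_k\sin^2\delta_k&=\tau_m(\sin^2\vartheta)+\tfrac14\En(e^{2i\vartheta}),\label{eq:area}\\
\sum_k\Theta(\delta_k)&\equiv\tau_m(\Theta(\vartheta))\pmod{\mathbb{Z}}.\label{eq:volume}
\end{align}
\end{theorem}

One may think of each $\delta_k$ as a half-space of signed volume $\Theta(\delta_k)$ and perimeter $\sin^2\delta_k$. The theorem splits the volume and the perimeter in \eqref{eq:main} into such half-spaces, and Theorem~\ref{thrm:main} follows because one half-space is cheaper than several.

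The idea of the proof is that $H_f=f-\Phi(f)$ is a non-commutative Hankel operator, and that $\Tr(H_fH_gH_h)=\tau_m(fgh)$. We integrate this formula along a path of unitaries to compute a regularized determinant. Several ingredients have a history. Commutators with right annihilation operators represent difference quotients in Voiculescu's theory of dual systems \cite{Voiculescu}, and Miyagawa \cite{Miyagawa} used them, together with Hankel matrices, to characterize rational operators. Reading a trace as the index of a pair of representations is the method of Connes' proof \cite{Connes} of the Pimsner--Voiculescu theorem. For a projection, our cubic formula becomes the index formula $\Tr(p-q)^3$ of \cite{ASS}. To our knowledge, the sum rule and the inequalities \eqref{eq:main} and \eqref{eq:density} are new.

\section{Proof of Theorem~\ref{thrm:sumRule}.}
Let $\mathcal{F}$ be the Hilbert space with orthonormal basis $e_u$, indexed by the finite words $u$ in the letters $1,\dots,n$. We write $|u|$ for the length of $u$ and $\bar u$ for its reversal. Let $\Omega=e_\emptyset$, and let $P$ be the projection onto $\mathbb{C}\Omega$. Define $\ell_ue_t=e_{ut}$ and $r_je_t=e_{tj}$. Then
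$$S_j=\ell_j+\ell_j^*,\qquad\tau(f)=\langle f\Omega,\Omega\rangle,$$
and $\Omega$ is separating for $M$. Since $r_i^*r_j=\delta_{ij}$ and $\sum_jr_jr_j^*=1-P$, the map $\Phi$ is a $*$-homomorphism with $\Phi(1)=1-P$. The algebra $M_m(M)$ acts on $\mathbb{C}^m\otimes\mathcal{F}$, where we continue to write $r_j$ and $P$ for $1\otimes r_j$ and $1\otimes P$.

The map $c\otimes a\otimes b\mapsto c\otimes aPb$ is an isometric bimodule map into the Hilbert--Schmidt operators. Since $[r_j^*,S_k]=\delta_{jk}P$, it identifies $\partial_jf$ with $[r_j^*,f]$ for every matrix polynomial $f$. We use
$$\partial_jf=[r_j^*,f],\qquad\En(f)=\sum_j\Vert[r_j^*,f]\Vert_{\HS}^2$$
as the definition for all $f\in M_m(M)$. Formula \eqref{eq:energy} below shows that this is the usual closed form. Let $\Dom$ be the set of $f\in M_m(M)$ with $\En(f)<\infty$, and put
$$H_f=f-\Phi(f).$$
For $f\in M$ let $\hat f(w)=\langle f\Omega,e_w\rangle$. For $f\in M_m(M)$ let $\hat f(w)$ be the matrix of the coefficients of the entries.

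\begin{lemma}\label{lem:Hankel}
With the above notation, we have:\\
(i) The $(u,v)$ block of $H_f$ is $\hat f(u\bar v)$.\\
(ii) $r_j^*H_f=H_fr_j=\partial_jf$.\\
(iii) $\Vert H_f\Vert_{\HS}^2=\Vert f\Vert_2^2+\En(f)$.\\
(iv) $\Dom$ is a $*$-algebra closed under holomorphic functional calculus.
\end{lemma}
\begin{proof}
For (i) we may assume that $m=1$. The Wick formula (see e.g.\ \cite{BS}) states that the polynomial $U_w\in M$ with $U_w\Omega=e_w$ is $U_w=\sum_{w=u\bar v}\ell_u\ell_v^*$. It follows that
\begin{equation}\label{eq:entries}
\langle fe_y,e_x\rangle=\sum_{x=ut,\ y=vt}\hat f(u\bar v)
\end{equation}
for $f=U_w$. The sum is finite and both sides are weakly continuous in $f$, so \eqref{eq:entries} holds for all $f\in M$. Now $\langle\Phi(f)e_y,e_x\rangle$ equals $\langle fe_{y'},e_{x'}\rangle$ if $x=x'j$ and $y=y'j$ for some letter $j$, and vanishes otherwise. It therefore consists of the terms of \eqref{eq:entries} with $t\neq\emptyset$. This proves (i).

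By (i), the $(u,v)$ blocks of $r_j^*H_f$ and of $H_fr_j$ both equal $\hat f(uj\bar v)$. Also $r_j^*\Phi(f)=fr_j^*$. This gives (ii). Since $PH_f=Pf$ and $P+\sum_jr_jr_j^*=1$, we get (iii). A word $w$ has $|w|+1$ factorizations $u\bar v$, so (i) and (iii) yield
\begin{equation}\label{eq:energy}
\En(f)=\sum_w|w|\,\Vert\hat f(w)\Vert_{\HS}^2 .
\end{equation}

Finally, $H_{f^*}=H_f^*$ and $H_{fg}=H_fg+\Phi(f)H_g$. Hence $\Dom$ is a Banach $*$-algebra with the norm $\Vert f\Vert+\Vert H_f\Vert_{\HS}$. It is closed under inverses, because $\partial_j(g^{-1})=-g^{-1}(\partial_jg)g^{-1}$. This proves (iv).
\end{proof}

\begin{lemma}\label{lem:cubic}
If $f,g,h\in\Dom$, then $\Tr(H_fH_gH_h)=\tau_m(fgh)$.
\end{lemma}
\begin{proof}
Expanding both sides in matrix entries, we may assume that $m=1$. By Lemma~\ref{lem:Hankel},
\begin{equation}\label{eq:triangle}
\Tr(H_fH_gH_h)=\sum_{u,v,s}\hat f(u\bar v)\,\hat g(v\bar s)\,\hat h(s\bar u).
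\end{equation}
The series converges absolutely, since the three matrices are Hilbert--Schmidt. On the other hand, \eqref{eq:entries} gives
\begin{align*}
\tau(fgh)&=\sum_x\sum_y\langle fe_x,\Omega\rangle\langle ge_y,e_x\rangle\langle h\Omega,e_y\rangle\\
&=\sum_x\sum_y\ \sum_{x=vt,\ y=st}\hat f(\bar t\,\bar v)\,\hat g(v\bar s)\,\hat h(st).
\end{align*}
After the substitution $u=\bar t$, this is a rearrangement of \eqref{eq:triangle}.
\end{proof}

We now introduce the determinant. The function
$$G(z)=z\exp\Big(-\frac{z-z^{-1}}2\Big)$$
is holomorphic and nowhere zero on $\mathbb{C}\setminus\{0\}$, and $G-1$ has a zero of order three at $z=1$. Thus if $V$ is unitary and $V-1$ is Hilbert--Schmidt, then $G(V)-1$ is trace class. If $V$ has eigenvalues $e^{2i\delta_k}$ with $-\pi/2<\delta_k\leq\pi/2$, then $\sum\delta_k^2<\infty$. Hence $\sum|\Theta(\delta_k)|<\infty$, and the Fredholm determinant is
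\begin{equation}\label{eq:det}
\det G(V)=\prod_ke^{i(2\delta_k-\sin2\delta_k)}=\exp\Big(2\pi i\sum_k\Theta(\delta_k)\Big).
\end{equation}

\begin{lemma}\label{lem:derivative}
Let $V_t$ be a path of unitaries such that $V_t-1$ is of class $C^1$ in the Hilbert--Schmidt norm. Then
$$\frac{d}{dt}\det G(V_t)=\det G(V_t)\cdot\tfrac12\Tr\big((2-V_t-V_t^*)\dot V_tV_t^*\big).$$
\end{lemma}
\begin{proof}
Write $G(z)=1+\sum_{k\in\mathbb{Z}}c_k(z-1)^3z^k$, where $\sum(1+|k|)|c_k|<\infty$. The derivative of $(V_t-1)^3V_t^k$ is a sum of $|k|+3$ products, each of which contains $\dot V_t$ and at least two factors $V_t-1$. So $G(V_t)-1$ is of class $C^1$ in the trace norm. By the formula for the derivative of a Fredholm determinant (see e.g.\ \cite{Simon}), the logarithmic derivative of $\det G(V_t)$ is $\Tr(G(V_t)^{-1}\frac d{dt}G(V_t))$. Since $G(V_t)^{-1}$ commutes with $V_t$, cyclicity of the trace, applied to each product, turns this into $\Tr(G(V_t)^{-1}G'(V_t)\dot V_t)$. It remains to note that $zG'(z)/G(z)=\frac12(2-z-z^{-1})$.
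\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:sumRule}]
For $0\leq t\leq2$ put
$$A_t=e^{it\vartheta},\qquad B_t=e^{it\Phi(\vartheta)},\qquad V_t=A_tB_t^*,\qquad g_t=A_t-1.$$
Then $g_t\in\Dom$. Since $\Phi$ is a $*$-homomorphism, $\Phi(g_t)=B_t-1$. Therefore
\begin{equation}\label{eq:VandH}
A_t-B_t=H_{g_t},\qquad V_t-1=H_{g_t}B_t^* .
\end{equation}
In particular, $V_2-1$ is Hilbert--Schmidt. By Lemma~\ref{lem:Hankel}(iii),
$$4\sum_k\sin^2\delta_k=\Vert V_2-1\Vert_{\HS}^2=\Vert g_2\Vert_2^2+\En(g_2)=4\tau_m(\sin^2\vartheta)+\En(e^{2i\vartheta}).$$
This is \eqref{eq:area}.

Next, $\dot V_t=iA_tH_\vartheta B_t^*$ is continuous in the Hilbert--Schmidt norm, so Lemma~\ref{lem:derivative} applies. We have $\dot V_tV_t^*=iA_tH_\vartheta A_t^*$ and, by \eqref{eq:VandH},
$$A_t^*(2-V_t-V_t^*)A_t=(A_t-B_t)^*(A_t-B_t)=H_{g_t^*}H_{g_t}.$$
Using Lemma~\ref{lem:cubic}, we find that the logarithmic derivative of $\det G(V_t)$ is
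$$\frac i2\Tr(H_{g_t^*}H_{g_t}H_\vartheta)=\frac i2\tau_m(g_t^*g_t\vartheta)=i\,\tau_m\big((1-\cos t\vartheta)\vartheta\big).$$
Since $V_0=1$, integration over $[0,2]$ gives
$$\det G(V_2)=\exp\big(i\,\tau_m(2\vartheta-\sin2\vartheta)\big)=\exp\big(2\pi i\,\tau_m(\Theta(\vartheta))\big).$$
Comparing with \eqref{eq:det} proves \eqref{eq:volume}.
\end{proof}

\section{Proof of Theorem~\ref{thrm:main}.}
We need two more lemmas. The first gives the inequality, and the second identifies the cases of equality.

\begin{lemma}\label{lem:subadditive}
Let $x_k$ be real numbers with $\sum|x_k|<\infty$ and $\sum K(x_k)<\infty$. Then $K(\sum x_k)\leq\sum K(x_k)$. Equality holds if and only if at most one $x_k$ is not an integer.
\end{lemma}
\begin{proof}
The function $K$ is continuous, even and $1$-periodic, and $K(0)=0$. From $\Theta'(t)=\frac2\pi\sin^2t$ we get $K'(x)=\pi\cot\theta(x)$ on $(0,1)$. So $K$ is increasing and strictly concave on $[0,\frac12]$. Put $\tilde K(s)=K(\min(s,\frac12))$. Then $\tilde K$ is nondecreasing and $\tilde K(s)/s$ is strictly decreasing on $(0,\infty)$. Hence $\tilde K(s+t)<\tilde K(s)+\tilde K(t)$ for $s,t>0$.

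Since $K(x)=\tilde K(\operatorname{dist}(x,\mathbb{Z}))$, it follows that $K(x+y)\leq K(x)+K(y)$, with strict inequality unless $x$ or $y$ is an integer. Induction and continuity give the inequality for series. If two terms are not integers, we merge these two first and get strict inequality. If at most one term is not an integer, periodicity gives equality.
\end{proof}

The next lemma is a rank one case of Kronecker's theorem; compare \cite{Miyagawa}.

\begin{lemma}\label{lem:rankOne}
Let $w\in M_m(M)$ be unitary. Then $H_{w-1}$ has rank one if and only if $w$ has the form of the right-hand side of \eqref{eq:extremal}.
\end{lemma}
\begin{proof}
For complex $\zeta=(\zeta_j)$ with $\sum|\zeta_j|^2<1$, let $\zeta^u=\zeta_{u_1}\cdots\zeta_{u_{|u|}}$ and put
$$\xi_\zeta=\sum_u\zeta^ue_u,\qquad Z_\zeta=1+\sum_j\zeta_j^2-\sum_j\zeta_jS_j .$$
Since $\sum_j\zeta_j\ell_j\xi_\zeta=\xi_\zeta-\Omega$ and $\ell_j^*\xi_\zeta=\zeta_j\xi_\zeta$, we have
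\begin{equation}\label{eq:Zxi}
Z_\zeta\xi_\zeta=\Omega .
\end{equation}

Suppose that $g=w-1$ and that $H_g$ has rank one. By Lemma~\ref{lem:Hankel}(ii), the range of $H_g$ is invariant under each $r_j^*$. It is thus spanned by a vector $\xi=\sum_u\xi(u)\otimes e_u$ with $\xi(uj)=\zeta_j\xi(u)$ for some scalars $\zeta_j$. So $\xi=\xi(\emptyset)\otimes\xi_\zeta$, and $\sum|\zeta_j|^2<1$ because $\xi$ has finite norm. For $x\in\mathbb{C}^m$ we have $g(x\otimes\Omega)=H_g(x\otimes\Omega)$, so that
$$g(x\otimes\Omega)=Cx\otimes\xi_\zeta$$
for a matrix $C$ of rank at most one. As $\Omega$ is separating, $C\neq0$, and \eqref{eq:Zxi} gives $(1\otimes Z_\zeta)g=C\otimes1$. Looking at a nonzero entry of $C$, we see that $Z_\zeta$ has a right inverse in the finite algebra $M$. Hence it is invertible, and $g=C\otimes Z_\zeta^{-1}$.

Applying $\mathrm{id}\otimes\tau$ to $g^*g=gg^*$ shows that $C$ is normal. So $C=\kappa e$, with $\kappa\neq0$ and $e$ a rank one projection. Then $w=(1-e)\otimes1+e\otimes w_0$, where $w_0=1+\kappa Z_\zeta^{-1}$ is unitary. Its Cayley transform
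$$Y=-i-2i(w_0-1)^{-1}=-i-2i\kappa^{-1}Z_\zeta$$
is self-adjoint and affine in the $S_j$, and $w_0=(Y-i)(Y+i)^{-1}$.

Conversely, let $w$ be as in \eqref{eq:extremal}, so that $w-1=-2i\,e\otimes(Y+i)^{-1}$. The equation $1+\kappa^2\Vert a\Vert^2=-\kappa(b+i)$ has a root with $|\kappa|\,\Vert a\Vert<1$. This is clear if $a=0$. Otherwise the two roots have product $\Vert a\Vert^{-2}$ and non-real sum, so they cannot both have modulus $\Vert a\Vert^{-1}$. For $\zeta=\kappa a$ we get $Z_\zeta=-\kappa(Y+i)$, and so $(Y+i)^{-1}\Omega=-\kappa\xi_\zeta$ by \eqref{eq:Zxi}. The $(u,v)$ block of $H_{w-1}$ is therefore $2i\kappa\,\zeta^u\zeta^ve$, and $H_{w-1}$ has rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:main}]
If $\En(W(f))=\infty$, then \eqref{eq:main} is strict. In this case $W(f)$ is not of either listed form, since these have finite energy.

Assume then that $W(f)\in\Dom$, and put $\vartheta=\theta(f)$. Although $\theta$ is not Lipschitz, the definition of $\Theta$ gives
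$$\vartheta=\pi f+\tfrac12\operatorname{Im}W(f),$$
so $\vartheta\in\Dom$. By \eqref{eq:volume}, Lemma~\ref{lem:subadditive} and \eqref{eq:area},
$$K(\tau_m(f))=K\Big(\sum_k\Theta(\delta_k)\Big)\leq\sum_k\sin^2\delta_k=\tau_m(K(f))+\tfrac14\En(W(f)).$$
The number $\Theta(\delta_k)\in(-\frac12,\frac12]$ is an integer only if $\delta_k=0$. So equality holds exactly when at most one $\delta_k$ is nonzero. By \eqref{eq:VandH}, this means that $H_{W(f)-1}$ has rank at most one. Rank zero means that $W(f)=1$, and rank one is described by Lemma~\ref{lem:rankOne}.
\end{proof}

\section{Proof of Theorem~\ref{thrm:Lipschitz}.}\label{sec:Lipschitz}
We first justify the statements made about $\Lip$ in the introduction. With $E=\mathrm{id}\otimes\tau$, we have for $x,y\in M_m(M)$
$$\Vert xPy\Vert_{\HS}^2=\Tr\big(E(x^*x)E(yy^*)\big)\leq\Vert x\Vert_2^2\Vert y\Vert_2^2 .$$
If $f$ is a matrix polynomial, then $\partial_jf$ is a finite sum of operators $aPb$ with $a,b\in M_m(M)$, and so $\Lip(f)<\infty$. If $f=a_0\otimes1+\sum a_j\otimes S_j$, then $\partial_jf=a_j\otimes P$. The same formula gives $\Lip(f)^2=\sup\sum_j|\langle a_j\xi,\eta\rangle|^2$, the supremum being over unit vectors $\xi,\eta\in\mathbb{C}^m$. This is $\sigma_*^2$.

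Now let $f$, $L$ and $\mu$ be as in Theorem~\ref{thrm:Lipschitz}. Put $N(a)=\mu((-\infty,a])$, and let $\varrho$ be the density of the absolutely continuous part of $\mu$.

\begin{lemma}\label{lem:pointwise}
For Lebesgue-almost every $a$, we have $\sqrt{K(N(a))}\leq\pi L\varrho(a)$.
\end{lemma}
\begin{proof}
For $\varepsilon>0$ put $f_\varepsilon=\Psi((a-f)/\varepsilon)$ and $R=(a+i\varepsilon-f)^{-1}$. Then $f_\varepsilon\in\Dom$ by Lemma~\ref{lem:Hankel}(iv), and $W(f_\varepsilon)=1-2i\varepsilon R$. Let
$$\varrho_\varepsilon(a)=\frac\varepsilon\pi\Vert R\Vert_2^2=\frac1\pi\int\frac{\varepsilon\,d\mu(x)}{(a-x)^2+\varepsilon^2}$$
be the Poisson integral of $\mu$. Since $K=\frac14|W-1|^2$ and $\partial_jR=R(\partial_jf)R$, we have
$$\tau_m(K(f_\varepsilon))=\pi\varepsilon\varrho_\varepsilon(a),\qquad
\tfrac14\En(W(f_\varepsilon))\leq\varepsilon^2L^2\Vert R\Vert_2^4=\pi^2L^2\varrho_\varepsilon(a)^2 .$$
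Theorem~\ref{thrm:main} therefore gives
$$K(\tau_m(f_\varepsilon))\leq\pi\varepsilon\varrho_\varepsilon(a)+\pi^2L^2\varrho_\varepsilon(a)^2 .$$
Let $\varepsilon\to0$. If $a$ is not an atom of $\mu$, then $\tau_m(f_\varepsilon)\to N(a)$. By Fatou's theorem, $\varrho_\varepsilon(a)\to\varrho(a)<\infty$ for almost every $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:Lipschitz}]
Fix $1\leq k\leq m$. On the interval $J_k=\{a:k-1<N(a)<k\}$ consider the nondecreasing function
$$h(a)=\alpha(N(a)-k+1).$$
We have $N'=\varrho$ almost everywhere, and $\alpha'=\pi/\sqrt K$ on $(0,1)$. So Lemma~\ref{lem:pointwise} says that $Lh'\geq1$ almost everywhere on $J_k$. An increment of a nondecreasing function is at least the integral of its derivative. Hence
\begin{equation}\label{eq:expanding}
b-a\leq L\,(h(b)-h(a))\qquad\text{for }a<b\text{ in }J_k .
\end{equation}

Let $Q(x)=\inf\{a:N(a)\geq x\}$, $0<x<m$. Then $\mu$ is the image of Lebesgue measure on $(0,m)$ under $Q$. Define
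$$\lambda_k(s)=Q\big(k-1+\sigma([-2,s])\big),\qquad-2<s<2 .$$
These functions are nondecreasing, all values of $\lambda_k$ are at most all values of $\lambda_{k+1}$, and $\mu=\sum_k(\lambda_k)_*\sigma$.

Suppose that $\lambda_k(s)<a<b<\lambda_k(s')$. Then
$$k-1+\sigma([-2,s])\leq N(a)\leq N(b)<k-1+\sigma([-2,s']).$$
Thus $a,b\in J_k$ and $s\leq h(a)\leq h(b)\leq s'$. By \eqref{eq:expanding}, $b-a\leq L(s'-s)$. It follows that $\lambda_k$ is $L$-Lipschitz, and we extend it to $[-2,2]$ by continuity.

The same argument shows that $(s_k,t_k)\subset J_k$. For $x$ in this interval, \eqref{eq:expanding} and $|h|\leq2$ give
$$x-s_k\leq L(2+h(x)),\qquad t_k-x\leq L(2-h(x)).$$
Multiplying these and using Lemma~\ref{lem:pointwise} again, we get for almost every such $x$
$$(x-s_k)(t_k-x)\leq L^2(4-h(x)^2)=4L^2K(N(x))\leq4\pi^2L^4\varrho(x)^2 .$$
This is \eqref{eq:density}.
\end{proof}

For nonzero projections $p,q\in M$, let $d(p,q)$ be the supremum of the numbers $\delta\geq0$ for which there is a self-adjoint $f\in M$ with
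$$\Lip(f)\leq1,\qquad pfp\leq0,\qquad qfq\geq\delta q .$$
The same formula defines the distance between two subsets of a metric space.

\begin{corollary}\label{cor:enlargement}
If $d(p,q)>0$, then
$$d(p,q)\leq\alpha(1-\tau(q))-\alpha(\tau(p)).$$
Equality holds for $p=1_{[-2,a]}(S_1)$ and $q=1_{[b,2]}(S_1)$, where $-2<a<b<2$.
\end{corollary}
\begin{proof}
Take $f$ and $\delta>0$ as in the definition, and let $\lambda$ be the function given by Theorem~\ref{thrm:Lipschitz}. Since $p\wedge1_{(0,\infty)}(f)=0$, we have $\tau(p)\leq\sigma(\{\lambda\leq0\})$. Hence $\lambda(\alpha(\tau(p)))\leq0$. In the same way, $\lambda(\alpha(1-\tau(q)))\geq\delta$. The inequality follows because $\lambda$ is nondecreasing and $1$-Lipschitz. For the last statement take $f=S_1-a$.
\end{proof}

\section{An analog of Theorem~\ref{thrm:main} for free Gibbs laws.}\label{sec:Gibbs}
In this section $n$ is finite, $V$ is a self-adjoint polynomial in $n$ non-commuting variables, and $DV=(D_1V,\dots,D_nV)$ is its cyclic gradient. Let $c>0$. Following \cite{GS}, we call $V$ \emph{$(c,R)$-convex} if
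\begin{equation}\label{eq:convex}
\sum_j\big\{D_jV(Y)-D_jV(Y'),\,Y_j-Y_j'\big\}\geq2c\sum_j(Y_j-Y_j')^2
\end{equation}
for all self-adjoint tuples $Y,Y'$ in any $C^*$-algebra whose entries have norm at most $R$. The braces denote the anticommutator.

We use the following result \cite[Lemma 2.1 and Theorem 2.2]{GS}. There is a constant $R_0$, depending on $n$, $c$ and $DV(0)$, such that if $V$ is $(c,R)$-convex with $R\geq R_0$, then the equation
$$dX_t=dB_t-\tfrac12DV(X_t)\,dt,\qquad X_0=0,$$
driven by a free Brownian motion $B$, has a self-adjoint solution with $\Vert X_t\Vert\leq R$ for all $t\geq0$. Moreover, as $t\to\infty$ the law of $X_t$ converges to a law $\tau_V$ with conjugate variables $DV$. This is the free Gibbs law of $V$. The hypothesis holds, for example, for all sufficiently small self-adjoint perturbations of the quadratic potential.

Fix a self-adjoint $m\times m$ matrix polynomial $g$, and let $Y$ be a self-adjoint $n$-tuple in a tracial von Neumann algebra. Let $\Gamma_Y$ be the joint spectral measure, at the vector $(\partial_jg(Y))_j$, of left and right multiplication by $g(Y)$. For $\chi\in C^1(\mathbb{R})$ put
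$$\En_Y(\chi(g))=\iint\left|\frac{\chi(s)-\chi(t)}{s-t}\right|^2d\Gamma_Y(s,t),$$
with the quotient read as $\chi'(s)$ on the diagonal. For polynomial $\chi$, the Leibniz rule shows that this equals $\sum_j\Vert\partial_j(\chi(g))(Y)\Vert_2^2$. Define $\Lip_Y(g)$ by the formula in the introduction, with $\partial_jg(Y)$ in place of $\partial_jf$ and $W^*(Y)$ in place of $M$.

\begin{theorem}\label{thrm:Gibbs}
Let $V$ be $(c,R)$-convex with $R\geq R_0$, and let $X$ have law $\tau_V$. Let $\psi\in C^1(\mathbb{R})$ be real, and put $f=\Theta(\psi(g(X)))$, so that $W(f)=e^{2i\psi(g(X))}$. Then
\begin{equation}\label{eq:Gibbs}
K(\tau_m(f))\leq\tau_m(K(f))+\frac1{4c}\En_X\big(e^{2i\psi(g)}\big).
\end{equation}
Moreover, the conclusions of Theorem~\ref{thrm:Lipschitz} hold for $g(X)$, with the constant $L=c^{-1/2}\Lip_X(g)$.
\end{theorem}

The potential $V=\frac c2\sum X_j^2$ shows that the constants are optimal. The connectedness of the spectrum of $g(X)$ for $m=1$ was proved in \cite{GS} by writing the diffusion as a continuous function of $B$. We use the same device but keep track of the Jacobian, in the spirit of the Brownian transport map of \cite{MS}. It matters here that Theorem~\ref{thrm:main} does not depend on the number of variables.

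For a tuple $T=(T_1,\dots,T_n)$ of polynomials in a finite semicircular family, let $\Jac T=(\partial_jT_i)_{i,j}$. This is a rectangular matrix over $M\bar\otimes M^{op}$.

\begin{lemma}\label{lem:transport}
There are self-adjoint $n$-tuples $T^{(l)}$ of polynomials in finite semicircular families which are uniformly bounded in norm, converge in law to $X$, and satisfy $\limsup_l\Vert\Jac T^{(l)}\Vert^2\leq1/c$.
\end{lemma}
\begin{proof}
For a self-adjoint tuple $Y$ in a tracial von Neumann algebra $\mathcal{A}$, let $\mathscr{H}(Y)=(\partial_jD_iV(Y))_{i,j}\in M_n(\mathcal{A}\bar\otimes\mathcal{A}^{op})$. We first show that
\begin{equation}\label{eq:Hessian}
\operatorname{Re}\mathscr{H}(Y)\geq c\qquad\text{if }\Vert Y\Vert\leq R .
\end{equation}
By continuity we may assume that $\Vert Y\Vert<R$. Let $S'$ be a semicircular variable free from $\mathcal{A}$, and write $(a\otimes b)\#S'=aS'b$. The map $\xi\mapsto\xi\#S'$ is an $L^2$ isometry on the algebraic tensor product. Call an $n$-tuple $\xi$ of such tensors \emph{real} if $\xi\#S'$ is self-adjoint.

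For real $\xi$, the derivative of $DV(Y+s\,\xi\#S')$ at $s=0$ is $(\mathscr{H}(Y)\xi)\#S'$. Hence $\mathscr{H}(Y)\xi$ is real, and taking the trace in \eqref{eq:convex} gives $\langle\mathscr{H}(Y)\xi,\xi\rangle\geq c\Vert\xi\Vert_2^2$. Every tuple has the form $\xi'+i\xi''$ with $\xi',\xi''$ real, and inner products of real tuples are real. This proves \eqref{eq:Hessian}.

Now fix $t>0$ and $0<\varepsilon<c/2$. For a large integer $N$, put $h=t/N$ and define
$$Y_0=0,\qquad Y_{k+1}=Y_k-\tfrac h2DV(Y_k)+\sqrt h\,S^{(k)},\qquad0\leq k<N,$$
where $S^{(k)}=h^{-1/2}(B_{(k+1)h}-B_{kh})$. The entries of the $S^{(k)}$ form a standard semicircular family, and each $Y_k$ is a tuple of self-adjoint polynomials in this family.

The path $X_s$ is H\"older continuous of exponent $1/2$ in norm. So $X_{kh}$ satisfies the same recursion up to an error $O(h^{3/2})$ at each step. Since $DV$ is Lipschitz in norm on the ball of radius $R+1$, the discrete Gronwall lemma gives $\max_k\Vert Y_k-X_{kh}\Vert=O(h^{1/2})$. By \eqref{eq:Hessian}, for large $N$ the matrices $\mathscr{H}(Y_k)$ are uniformly bounded and have real part at least $c-\varepsilon$. Thus, for large $N$,
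$$\Vert1-\tfrac h2\mathscr{H}(Y_k)\Vert^2\leq1-h(c-2\varepsilon).$$

By the chain rule,
$$\Jac Y_{k+1}=\big(1-\tfrac h2\mathscr{H}(Y_k)\big)\Jac Y_k+\sqrt h\,\Jac S^{(k)} .$$
Here $\Jac S^{(k)}(\Jac S^{(k)})^*=1$. Also $\Jac Y_k(\Jac S^{(k)})^*=0$, because $Y_k$ does not involve $S^{(k)}$. Therefore
$$\Vert\Jac Y_{k+1}\Vert^2\leq\big(1-h(c-2\varepsilon)\big)\Vert\Jac Y_k\Vert^2+h .$$
By induction, $\Vert\Jac Y_N\Vert^2\leq(c-2\varepsilon)^{-1}$. It remains to take $T^{(l)}=Y_N$ for $t=l$, $\varepsilon=c/(l+2)$ and $N$ so large that the above estimates hold and $\Vert Y_N-X_l\Vert\leq1/l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:Gibbs}]
Let $T=T^{(l)}$. For a polynomial $u$, the row of difference quotients of $u(T)$ with respect to the semicircular variables is the row $(\partial_iu(T))_i$ multiplied on the right by $\Jac T$. Applying this to the entries of $\chi(g)$, we get
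\begin{equation}\label{eq:chain}
\En\big(\chi(g(T))\big)\leq\Vert\Jac T\Vert^2\,\En_T(\chi(g))
\end{equation}
for polynomial $\chi$. By \eqref{eq:energy}, $\En$ is lower semicontinuous on $L^2$. So \eqref{eq:chain} extends to all $\chi\in C^1(\mathbb{R})$ by approximation in the $C^1$ norm on a compact interval.

In particular $f_l=\Theta(\psi(g(T)))$ has finite energy. Theorem~\ref{thrm:main} and \eqref{eq:chain} give
$$K(\tau_m(f_l))\leq\tau_m(K(f_l))+\tfrac14\Vert\Jac T\Vert^2\,\En_T\big(e^{2i\psi(g)}\big).$$
The spectral measure of $g(T)$ and the measure $\Gamma_T$ are supported in compact sets independent of $l$. Their moments are polynomials in the moments of $T$. Hence they converge weakly to the corresponding measures for $X$ as $l\to\infty$, and \eqref{eq:Gibbs} follows from Lemma~\ref{lem:transport}.

The proof of Theorem~\ref{thrm:Lipschitz} used Theorem~\ref{thrm:main} only through Lemma~\ref{lem:pointwise}. To prove that lemma for $g(X)$, apply \eqref{eq:Gibbs} with $\psi(x)=\frac\pi2+\arctan\frac{a-x}\varepsilon$. Then $e^{2i\psi(x)}=1-2i\varepsilon(a+i\varepsilon-x)^{-1}$, so the last term of \eqref{eq:Gibbs} is at most
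$$c^{-1}\varepsilon^2\Lip_X(g)^2\,\Vert(a+i\varepsilon-g(X))^{-1}\Vert_2^4=\pi^2L^2\varrho_\varepsilon(a)^2 .$$
The rest of the proof is unchanged.
\end{proof}

\end{document}
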